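\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\be}{\mathbf e}
\newcommand{\tent}{t_{\rm ent}}
\newcommand{\tdis}{t_{\rm dis}}

\subjclass[2020]{Primary 60J60, 76F25; Secondary 37D25, 35Q35}
\keywords{Cutoff phenomenon; enhanced dissipation; exponential mixing; Lyapunov exponent}

\begin{document}
\title[Cutoff for exponentially mixing flows]{Cutoff and optimal enhanced dissipation\\ for exponentially mixing flows}
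\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a passive scalar with small diffusivity $\kappa$, stirred by an exponentially mixing incompressible flow. On the two-dimensional torus we prove that every stationary $C^2$ flow of this kind has a cutoff. A typical point source reaches equilibrium in total variation abruptly at time $\lambda^{-1}\log(1/\kappa)$, where $\lambda$ is the Lyapunov exponent, and a fixed initial datum does so at half that time. In any dimension we prove that exponential mixing by a $C^{1,\alpha}$ flow forces a dissipation time $O(\log(1/\kappa))$. This order is optimal and improves on the general bound $O(\log^2(1/\kappa))$. The proof of cutoff adapts the pile decomposition used by Caputo, Quattropani and Sau for mean-field exchange models.
\end{abstract}

\maketitle

\section{Introduction}

The spreading of heat, pollutants or reactants in a fluid results from stirring and molecular diffusion. Stirring alone brings a concentration no closer to uniform in any $L^q$ norm, while diffusion alone, with diffusivity $\kappa$, needs a time of order $1/\kappa$. Together they can act much faster. This effect is known as enhanced dissipation; see \cite{CKRZ} and the survey \cite{CCIM}.

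A smooth flow can mix at most exponentially fast, and it is natural to ask how quickly such a flow dissipates a scalar. Feng and Iyer \cite{FI} and Coti Zelati, Delgadino and Elgindi \cite{CDE} proved that the dissipation time of an exponentially mixing Lipschitz flow is $O(\log^2(1/\kappa))$. The lower bound is of order $\log(1/\kappa)$. This gap has been closed for several particular flows, each time with information beyond the mixing rate \cite{BBP21,CIS,ELM}. Whether exponential mixing alone gives the logarithmic bound has, to our knowledge, remained open, even for smooth flows.

A finer question is whether the approach to equilibrium is abrupt. For Markov chains, an abrupt transition is called a cutoff. Liang and West \cite{LW} reported numerical evidence of cutoffs in chaotic advection, and the Lagrangian stretching theory \cite{AFOG} suggests that the Lyapunov exponent sets the relevant time. Sharp constants are known for linear toral automorphisms with noise \cite{FW}, and explicit logarithmic bounds for Anosov and Bernoulli maps \cite{FNW,ILN}. We know of no proof of cutoff for a smooth chaotic flow on the torus.

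In this paper we answer the first question for $C^{1,\alpha}$ flows in all dimensions, and the second for stationary $C^2$ flows in dimension two.

\subsection{Advection--diffusion models}
Let $\T^d=\R^d/\Z^d$, equipped with Lebesgue measure. Let $u(t,x)$, $t\in\R$, be a divergence-free velocity field, measurable in $t$ and $C^1$ in $x$, with locally bounded norm. The scalar solves
\begin{equation}\label{eq:AD}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho\,,\qquad \kappa\in(0,1)\,.
\end{equation}
We write $S_{s,t}$ for the solution operator from time $s$ to time $t$, and $p_t(x,\cdot)$ for the solution issued from the Dirac mass $\delta_x$ at time $0$. The flow of $u$ from time $s$ to time $t$ is $\Phi_{s,t}$, so that $U_{s,t}f=f\circ\Phi_{t,s}$ is the solution operator for $\kappa=0$. We say that $u$ \emph{mixes from time $s\in\Z$ with constants $(D,\gamma)$} if, for all integers $t\ge0$ and all $f,g\in H^1$,
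\begin{equation}\label{eq:mix}
\Big|\int f\,(g\circ\Phi_{s,s+t})-\int f\int g\Big|\le De^{-\gamma t}\,\|\nabla f\|_2\|\nabla g\|_2\,.
\end{equation}

Since the standard smooth examples are random, we allow $u$ to be random in the cutoff theorem. We call $u$ a \emph{planar mixing flow} if $d=2$ and the following hold.
\begin{itemize}
\item \emph{Stationarity:} the law of $u$ is invariant and ergodic under the unit time shift.
\item \emph{Regularity:} $\E[M_0]<\infty$, where $M_j=\sup_{j\le t<j+1}\|u(t)\|_{C^2}$.
\item \emph{Mixing:} almost surely, $u$ mixes from time $0$ with a deterministic rate $\gamma>0$ and a finite random constant $D$.
\end{itemize}
Pierrehumbert's alternating sine shears with random phases \cite{Pie} form a planar mixing flow by \cite{BCG}. So do the stationary solutions of the stochastically forced Navier--Stokes equations studied in \cite{BBP22}.

\begin{proposition}\label{prop:lyap}
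For every planar mixing flow there is a deterministic $\lambda\in(0,\infty)$ such that $n^{-1}\log\|D\Phi_{0,n}(x)\|\to\lambda$ for almost every $(u,x)$.
\end{proposition}

\subsection{Main results}
For a planar mixing flow, define
\[
\mathsf d(t)=\E\int_{\T^2}\|p_t(x,\cdot)-1\|_1\dd x\,,\qquad \tent=\frac{\log(1/\kappa)}{\lambda}\,.
\]
The function $\mathsf d$ is non-increasing and takes values in $[0,2]$. We call $\tent$ the entropic time, as in \cite{BCS,CQS}, since $\lambda$ is the entropy rate of the flow by Pesin's formula.

\begin{theorem}\label{th:cutoff}
Let $u$ be a planar mixing flow and fix $c>0$. The following limits hold as $\kappa\to0$.
\begin{enumerate}
\item[(i)] $\mathsf d(c\,\tent)\to2$ if $c<1$, and $\mathsf d(c\,\tent)\to0$ if $c>1$.
\item[(ii)] For every $q\in[1,\infty)$ and every mean-zero $\rho_0\in L^q$, in probability,
\[
\|S_{0,\,c\tent/2}\,\rho_0\|_q\longrightarrow
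\begin{cases}\|\rho_0\|_q&\text{if }c<1\,,\\ 0&\text{if }c>1\,.\end{cases}
\]
\end{enumerate}
\end{theorem}

By Markov's inequality, (i) gives cutoff for most realizations of the flow and most starting points. If the law of $u$ is translation invariant, as for Pierrehumbert's flow, then $\mathsf d(t)=\E\|p_t(x,\cdot)-1\|_1$ for every $x$.

Our second theorem is deterministic and concerns worst-case data. The dissipation time is
\[
\tdis=\inf\Big\{t:\ \|S_{s,s+t}f\|_2\le\tfrac12\|f\|_2\ \text{ for all $s\ge0$ and all mean-zero $f$}\Big\}\,.
\]
Given $\alpha\in(0,1]$ and $M\ge1$, we assume that, for all $t,x,y$,
\begin{equation}\label{eq:holder}
\|\nabla u(t,x)\|\le M\,,\qquad \|\nabla u(t,x)-\nabla u(t,y)\|\le M|x-y|^\alpha\,.
\end{equation}

\begin{theorem}\label{th:dis}
Let $d\ge2$. Suppose that $u$ satisfies \eqref{eq:holder} and mixes from every integer time $s\ge0$ with the same constants $(D,\gamma)$. There are $C=C(\alpha,M,\gamma)$ and $\kappa_0=\kappa_0(d,\alpha,M,D,\gamma)>0$ such that
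\[
\tdis\le C\log(1/\kappa)\,,\qquad \kappa\le\kappa_0\,.
\]
\end{theorem}

\begin{remark}
The order is optimal for every Lipschitz flow. Indeed, $\|\nabla S_{0,t}f\|_2\le e^{Mt}\|\nabla f\|_2$, so a smooth datum loses only $O(\kappa e^{2Mt})$ of its energy by time $t$. The proof of Theorem \ref{th:dis} uses \eqref{eq:mix} at a bounded number of starting times, and only with $D\le\kappa^{-1/2}$. It therefore also covers stationary random flows that satisfy \eqref{eq:holder} and mix with a random $D$. For these, with probability tending to one, $S_{0,C\log(1/\kappa)}$ halves the $L^2$ norm of every mean-zero function.
\end{remark}

\subsection{Remarks, related work, and open problems}
Our starting point is the proof of cutoff for mean-field exchange models by Caputo, Quattropani and Sau \cite{CQS}, which builds on \cite{CQS24}. They write the configuration as a sum of \emph{piles}, each of which evolves by multiplicative updates. The logarithmic size of a typical pile obeys a law of large numbers, and this determines the entropic time. Atypical piles are discarded, and an exponential contraction estimate finishes the proof in a negligible extra time. See \cite{YZ} for a recent entropic cutoff for repeated averages on random regular graphs.

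We follow the same plan, with filaments as piles and with Oseledets' theorem as the law of large numbers. The last step has to change. The operator $S_{s,t}$ barely contracts $L^2$ over times $o(\log(1/\kappa))$, and our hypothesis \eqref{eq:mix} concerns only the equation without diffusion. We therefore launch piles from both ends of the time interval and count their crossings in the middle. This accounts for the factor two between parts (i) and (ii) of Theorem \ref{th:cutoff}.

Several other ideas are borrowed. Deriving independence from crossing stable and unstable curves goes back to Ornstein and Weiss \cite{OW} and Pesin \cite{Pes}. It is combined with exponential mixing in \cite{DKR}, where mixing is also used to produce a nonzero exponent. Lemma \ref{lem:tube} is a finite-time version of standard estimates in Pesin theory. For Theorem \ref{th:dis}, the final comparison with the inviscid equation follows \cite{CKRZ,FI,CDE}, and freezing the coefficients in Lagrangian coordinates is the wave-packet picture of \cite{AFOG}. The new ingredient there is Proposition \ref{prop:compare}, whose constant does not grow with the length of the time interval.

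We do not determine the cutoff window. When the finite-time Lyapunov exponents satisfy a central limit theorem, we expect a Gaussian profile on the scale $\sqrt{\log(1/\kappa)}$, in analogy with \cite{CQS}. We also leave open cutoff from the worst starting point, and cutoff for $d\ge3$. Finally, we do not know whether Theorem \ref{th:dis} holds for flows that are merely Lipschitz. It fails for families of flows that are only uniformly continuous in the $C^0$ sense of \cite{CIRS}.

\subsection{Organization of the paper}
Section \ref{sec:piles} defines the piles and outlines the argument. Section \ref{sec:tools} proves the auxiliary estimates, and Section \ref{sec:proofs} derives the two theorems from them.

\section{Piles and proof strategy}\label{sec:piles}

Except where Proposition \ref{prop:compare} and Theorem \ref{th:dis} are concerned, $u$ is a planar mixing flow. We put
\[
\eps=\sqrt\kappa\,,\qquad \ell=\log(1/\eps)\,,\qquad\text{so that}\quad \tent=2\ell/\lambda\,.
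\]
All limits are taken as $\kappa\to0$. The area of a set is denoted by $|\cdot|$.

\subsection{Pile dynamics}
Let $B$ be a two-sided Brownian motion independent of $u$. Let $\Psi_{s,t}$, $s,t\in\R$, be the flow of
\[
{\rm d}X_t=u(t,X_t)\dd t+\sqrt{2\kappa}\dd B_t\,.
\]
The noise is additive and $u$ is divergence-free, so each $\Psi_{s,t}$ is an area-preserving diffeomorphism. Take $X_0$ uniform and independent of $(u,B)$, and set $X_t=\Psi_{0,t}X_0$. Then every $X_t$ is uniform and independent of $(u,B)$, and the whole system is stationary under integer time shifts. Given $u$, the pair $(X_0,X_t)$ has density $p_t(x,y)$. The reversed path solves an equation of the same form with velocity $-u(-t,\cdot)$.

For $h\in\{2^{-k}:k\ge0\}$, let $[x]_h$ be the dyadic cell of side $h$ containing $x$. For an integer $i\ne0$, the \emph{pile issued from $[X_i]_h$} is the pair $\zeta$ formed by this cell and the increments of $B$ between times $i$ and $0$. Given $u$ and $\zeta$, the point $X_0$ is uniform on the set $\Psi_{i,0}([X_i]_h)$, which has area $h^2$. We write $f_\zeta$ for its density. Thus the mass started from a cell is an average of piles.

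Let $\be$ be the coordinate vector most stretched by $D\Psi_{i,0}$ at the center of the cell, and let $v$ be its image. The \emph{fibers} of $\zeta$ are the images under $\Psi_{i,0}$ of the segments of the cell parallel to $\be$. We parametrize a fiber by length along its segment. We label it by the transverse coordinate of that segment, which ranges over an interval of length $h$.

\subsection{Overlap of crossing piles}
Let $Q$ be a parallelogram with an affine chart onto $[0,1]^2$, and let $\theta\in(0,1/5)$. Write $V$ for the first coordinate of $v$ in this chart. A fiber \emph{crosses $Q$ horizontally} if $V\neq0$ and, in the chart,
\begin{itemize}
\item its intersection with $Q$ is an arc joining the left side to the right side;
\item along this arc, its velocity $w$ satisfies $\|w-(V,0)\|_\infty\le\theta|V|$.
\end{itemize}
Vertical crossings are defined by exchanging the two coordinates.

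Given a finite family $\cQ$ of disjoint parallelograms, let $Q(z)$ be the one containing $z$. The uncovered region is treated as one more atom, which no fiber crosses.

\begin{proposition}\label{prop:cross}
Condition on $u$. Let $\zeta$ and $\zeta'$ be the piles issued from $[X_i]_h$ and $[X_j]_{h'}$, where $i<0<j$. Let $b$ be the probability that the fiber of $\zeta$ through $X_0$ does not cross $Q(X_0)$ horizontally. Define $b'$ likewise for $\zeta'$ and vertical crossings. Then the law of $(\zeta,Q(X_0),\zeta')$ is within total variation distance $b+b'+5\theta$ of a law under which the outer variables are conditionally independent given the middle one.
\end{proposition}

\begin{proof}
The point $X_0$, the past noise and the future noise are independent. Hence $\zeta$ and $\zeta'$ are conditionally independent given $X_0$. With respect to the product of their laws and counting measure, $(\zeta,\zeta',Q(X_0))$ therefore has density $\int_Qf_\zeta f_{\zeta'}$. We compare this with the conditionally independent law of density $|Q|^{-1}\int_Qf_\zeta\int_Qf_{\zeta'}$.

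Fix $\zeta,\zeta'$ and $Q\in\cQ$. Let $I$ be the set of labels of the fibers of $\zeta$ that cross $Q$ horizontally, and let $m_\zeta(Q)$ be the $f_\zeta$-mass that they carry in $Q$. Define $I'$, $m_{\zeta'}(Q)$ and $V'$ likewise for vertical crossings. A crossing fiber stays in $Q$ for a parameter length at most $((1-\theta)|V|)^{-1}$. Since areas are preserved,
\[
m_\zeta(Q)\le\frac{|I|}{h^2(1-\theta)|V|}\,,\qquad
m_{\zeta'}(Q)\le\frac{|I'|}{h'^2(1-\theta)|V'|}\,.
\]

Let $O$ be the set of points of $Q$ that lie on a crossing fiber of each pile. Every horizontal crossing meets every vertical one, so the pair of labels maps $O$ onto $I\times I'$. By area preservation, the gradient of a label is the velocity of the fiber rotated by a right angle. The Jacobian of the pair of labels is thus the area spanned by the two velocities, which is at most $(1+\theta)^3|VV'||Q|$. The area formula gives
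\[
\int_Qf_\zeta f_{\zeta'}\ge\frac{|O|}{h^2h'^2}\ge\frac{|I||I'|}{h^2h'^2(1+\theta)^3|VV'||Q|}
\ge(1-5\theta)\,\frac{m_\zeta(Q)\,m_{\zeta'}(Q)}{|Q|}\,.
\]
The right-hand side is also a lower bound on the comparison density. Put $x_Q=\E[m_\zeta(Q)]/|Q|$ and $y_Q=\E[m_{\zeta'}(Q)]/|Q|$. These numbers lie in $[0,1]$, with $\sum_Q|Q|x_Q=1-b$ and $\sum_Q|Q|y_Q=1-b'$. Using $xy\ge x+y-1$, the common mass of the two laws is at least
\[
(1-5\theta)\sum_{Q\in\cQ}|Q|\,x_Qy_Q\ge1-5\theta-b-b'\,.\qedhere
\]
\end{proof}

\subsection{Strategy of proof}
We measure the dependence between two random variables by
\[
\beta(Y,Y')=\E\big\|{\rm Law}(Y,Y'\mid u)-{\rm Law}(Y\mid u)\otimes{\rm Law}(Y'\mid u)\big\|_{\rm TV}\,,
\]
so that $\mathsf d(t)=2\beta(X_0,X_t)$. This coefficient cannot increase when one argument is replaced by a function of itself, of $u$, and of fresh randomness. It changes by $o(1)$ when the conditional law of the pair changes by $o(1)$ in expected total variation.

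We say that $Q$ \emph{screens} $Y$ from $Y'$ if the law of $(Y,Q,Y')$ given $u$ is within $o(1)$, in expected total variation, of a law under which the outer variables are conditionally independent given the middle one. By the two properties above, screening implies
\begin{equation}\label{eq:screen}
\beta(Y,Y')\le\min\{\beta(Y,Q),\,\beta(Q,Y')\}+o(1)\,.
\end{equation}

Fix $\eta\in(0,1/4)$, and let $h_*$ be the dyadic number in $(\eps^{3\eta}/2,\eps^{3\eta}]$. A pair $(h,n)$, with $h$ dyadic and $n$ an integer, both depending on $\kappa$, is \emph{admissible} if
\begin{equation}\label{eq:adm}
\eta\ell\le\lambda n\le(1-\eta)\ell\,,\qquad \eps^\eta\ell^{-2}\le he^{\lambda n}\le\eps^\eta\,.
\end{equation}
In $n$ steps, a cell of side $h$ then typically becomes an almost straight filament of length about $\eps^\eta$.

\begin{proposition}\label{prop:screen}
Let $(h,n)$ and $(h',n')$ be admissible. There is a family $\cQ$, depending on $u$ and $\kappa$, such that $Q(X_0)$ screens $[X_{-n}]_h$ from $[X_{n'}]_{h'}$. Moreover, with probability $1-o(1)$, $Q(X_0)$ agrees with a function of $u$ and $[X_0]_{h_*}$.
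\end{proposition}

We shall apply this twice. Each application costs a time of about $\ell/\lambda$ and replaces one endpoint of the trajectory by a cell of side $h_*$. There are only $\eps^{-O(\eta)}$ such cells, so \eqref{eq:mix} decouples the two cells in an additional time $O(\eta\ell)$.

For Theorem \ref{th:dis} we split the $L^2$ energy into piles. Each of them is damped by factors in $[0,1]$, which leads to the following estimate.

\begin{proposition}\label{prop:compare}
Assume \eqref{eq:holder}, in any dimension, and put $t_0=\frac{\alpha}{200M}\log(1/\kappa)$. If $0\le t-s\le t_0$ and $\|f\|_2\le1$, then
\[
\|S_{s,t}f-U_{s,t}f\|_2\le\big(\|f\|_2^2-\|S_{s,t}f\|_2^2\big)^{1/2}+C_d\,\kappa^{\alpha/32}\,.
\]
\end{proposition}

\section{Preliminary estimates and main tools}\label{sec:tools}

\subsection{The Lyapunov exponent and regular orbits}
The map $(u,x)\mapsto(\sigma u,\Phi_{0,1}x)$, where $\sigma$ is the time shift, is invertible and preserves $\P\otimes{\rm Leb}$. Also $\log\|(D\Phi_{0,1})^{\pm1}\|\le M_0$ is integrable. So the limit $\lambda(u,x)\ge0$ in Proposition \ref{prop:lyap} exists, is finite, and is invariant.

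To see that it is constant, let $G=\arctan\lambda$ and let $\varphi$ be smooth with mean zero. For every $n$,
\[
\int\varphi(x)\,G(u,x)\dd x=\int\varphi(x)\,G(\sigma^nu,\Phi_{0,n}x)\dd x\,.
\]
On the right, replace $G$ by a mollification in $x$. By stationarity, the expected error is independent of $n$, and it is as small as we wish. The mollified integral tends to zero as $n\to\infty$, by \eqref{eq:mix}. Hence $G$ does not depend on $x$, and ergodicity makes it deterministic. We prove that $\lambda>0$ after the next two lemmas.

We use the two-sided form of Oseledets' theorem \cite[Chapter 3]{Arn}. If $\lambda=0$, then $\log\|D\Phi_{0,j}(x)\|=o(|j|)$. If $\lambda>0$, there are distinct lines $E_\pm(u,x)$, depending measurably on $(u,x)$, whose unit vectors $\be_\pm$ satisfy
\begin{equation}\label{eq:osel}
\log|D\Phi_{0,j}(x)\be_\pm|=\pm\lambda j+o(|j|)\,.
\end{equation}
Both statements hold almost surely, as $j\to+\infty$ and as $j\to-\infty$.

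Let $z_j=\Phi_{0,j}X_0$ be the noiseless orbit through $X_0$, and put $A_{i,j}=D\Phi_{i,j}(z_i)$. From now on $E_\pm$ and $\be_\pm$ are evaluated at $(u,X_0)$. Distances between nearby orbits are computed on lifts to $\R^2$.

\begin{lemma}\label{lem:reg}
Fix $H\ge1$ and let $T=\lceil H\ell\rceil$. There is a deterministic $\psi$, with $\sqrt\ell\le\psi=o(\ell)$, such that with probability $1-o(1)$ the following hold for all integers $i,j\in[-T,T]$:
\begin{enumerate}
\item[(a)] $\|A_{i,j}\|\le e^{\lambda|j-i|+\psi}$;
\item[(b)] if $|i-j|=1$, then $\|D^2\Phi_{i,j}\|_\infty\le e^\psi$ and $\|\Psi_{i,j}-\Phi_{i,j}\|_{C^1}\le\eps e^\psi$;
\item[(c)] if $\lambda>0$ and $j\ge0$, then $|A_{0,-j}\be_+|$ and $|A_{0,j}\be_-|$ are at most $e^{-\lambda j+\psi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove each bound with an error $o(T)$, in probability, in place of $\psi$. Recall that a $2\times2$ matrix of determinant one has the same norm as its inverse. If $\lambda=0$, then (a) follows from $A_{i,j}=A_{0,j}A_{0,i}^{-1}$.

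If $\lambda>0$, then \eqref{eq:osel} gives (c). Together with area preservation, it also shows that the angle between $A_{0,i}\be_+$ and $A_{0,i}\be_-$ is at least $e^{-o(T)}$, uniformly in $|i|\le T$. The matrix $A_{i,j}$ multiplies the lengths of these two vectors by $e^{\pm\lambda(j-i)+o(T)}$. This gives (a).

For (b), Gronwall's inequality bounds the two quantities on $[j,j+1]$ by $Ce^{CM_j}$ and by $Ce^{CM_j}\eps\sup_{0\le t\le1}|B_{j+t}-B_j|$. Since $\E[M_0]<\infty$, we have $\max_{|j|\le T}M_j=o(T)$ almost surely. The Brownian suprema are all at most $\ell$ with probability $1-o(1)$.
\end{proof}

We call the event in Lemma \ref{lem:reg} \emph{regular}. We write $a\lesssim b$ for $a\le e^{C\psi}b$, with $C$ an absolute constant. Note that $e^{C\psi}=\eps^{-o(1)}$ and that $e^\psi$ dominates every power of $\ell$.

\begin{lemma}\label{lem:tube}
Fix $\eta\in(0,1)$, and let $n\le T$ satisfy $\eps e^{\lambda n}\le\eps^\eta$. For small $\kappa$, the following hold on the regular event.
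\begin{enumerate}
\item[(i)] For $|j|\le n$ we have $|X_j-z_j|\le\eps e^{\lambda|j|+3\psi}$. The same bound holds for $|\Phi_{0,j}x-z_j|$ if $|x-X_0|\le\eps$.
\item[(ii)] If $he^{\lambda n}\le\eps^\eta$ and $i=\pm n$, then $\|D\Psi_{i,0}(x)-A_{i,0}\|\lesssim\eps^\eta e^{\lambda n}$ for all $x\in[X_i]_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two directions of time are symmetric, so we treat products running forward. Suppose that $\|\hat A_k-A_{k-1,k}\|\le\xi\le e^{-4\psi}$ for $i<k\le j$, and put $\hat A_{i,j}=\hat A_j\cdots\hat A_{i+1}$. Expand this product in the errors. By (a), a term with $r$ errors has norm at most $e^{\lambda(j-i)+(r+1)\psi}\xi^r$. Summing over the positions of the errors,
\begin{equation}\label{eq:pert}
\|\hat A_{i,j}-A_{i,j}\|\le e^{\lambda(j-i)+\psi}\big((1+\xi e^\psi)^{2T}-1\big)\le\xi e^{\lambda(j-i)+3\psi}\,.
\end{equation}
In particular $\|\hat A_{i,j}\|\le2e^{\lambda(j-i)+\psi}$. We use this with $\xi=\eps^\eta e^{5\psi}$.

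For (i), let $y_j$ be either of the two differences. Then $y_j=\hat A_jy_{j-1}+r_j$, where $|r_j|\le\eps e^\psi$ and $\hat A_j$ is the average of $D\Phi_{j-1,j}$ on the segment from $z_{j-1}$ to $z_{j-1}+y_{j-1}$. Assume that the bound holds before time $j$. By (b), $\|\hat A_k-A_{k-1,k}\|\le\xi$ for $k\le j$. Hence
\[
|y_j|\le(T+1)\cdot2e^{\lambda j+\psi}\cdot\eps e^\psi\le\eps e^{\lambda j+3\psi}\,.
\]

For (ii), take $i=-n$ and put $y_j=\Psi_{-n,j}x-X_j$. Now $y_j=\hat A_jy_{j-1}$, where $\hat A_j$ is the average of $D\Psi_{j-1,j}$ on the segment from $X_{j-1}$ to $X_{j-1}+y_{j-1}$. Using (b) and (i), the same induction gives $|y_j|\le4he^{\lambda(j+n)+\psi}\le4\eps^\eta e^\psi$ for $-n\le j\le0$. The one-step Jacobians of $\Psi$ along the orbit of $x$ are therefore within $\xi$ of $A_{j-1,j}$, and \eqref{eq:pert} applies to their product.
\end{proof}

\subsubsection{End of the proof of Proposition \ref{prop:lyap}}
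Suppose that $\lambda=0$, and take $H\ge3/\gamma$. By Lemma \ref{lem:tube}(i), with probability $1-o(1)$ the map $\Phi_{0,T}$ sends the $\eps$-ball around $X_0$ into the $\sqrt\eps$-ball around $z_T$. Let $f$ be a probability density on the first ball with $\|\nabla f\|_2\le C\eps^{-2}$. Let $g\in[0,1]$ equal $1$ on the second ball, with $\int g\le C\eps$ and $\|\nabla g\|_2\le C$. Then \eqref{eq:mix} gives $1\le C\eps+CD\eps$, which is impossible for small $\kappa$. \qed

\subsection{Proof of Proposition \ref{prop:screen}}
We first construct $\cQ$. Approximate the measurable pair $(E_+,E_-)$ in probability by functions that take finitely many transversal values and are constant in $x$ on dyadic cells. For each integer $r$, this gives a dyadic mesh $\varrho_r$, an angle $\vartheta_r>0$, and a basis attached to each $u$ and each cell of side $\varrho_r$, with two properties.
\begin{itemize}
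\item The basis consists of two unit vectors whose lines make an angle at least $\vartheta_r$.
\item With probability at least $1-1/r$, in the basis attached to $[X_0]_{\varrho_r}$, the line $E_+$ has slope at most $1/r$ relative to the first axis, and $E_-$ has slope at most $1/r$ relative to the second.
\end{itemize}
Let $r=r(\kappa)\to\infty$ so slowly that $r$, $1/\varrho_r$ and $1/\vartheta_r$ are at most $\ell$. Put $\theta=2/r$ and $\delta=\eps^{2\eta}$. Tile each cell of side $\varrho_r$ by parallelograms spanned by $\delta$ times its basis vectors, and let $\cQ$ consist of the tiles that are contained in their cell.

The uncovered area is $O(\delta\ell)$. The probability that $[X_0]_{h_*}$ meets the boundary of a tile is $O(h_*\ell/\delta)=o(1)$. This proves the last assertion of the proposition.

Let $\zeta$ and $\zeta'$ be the piles issued from $[X_{-n}]_h$ and $[X_{n'}]_{h'}$. Each cell is a function of its pile. By Proposition \ref{prop:cross}, it is therefore enough to show that $\E[b+b']\to0$. We treat $b$. The argument for $b'$ is the same, with time reversed and $E_-$ in place of $E_+$.

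Work on the regular event with $H\ge1/\lambda$, and write $A=A_{-n,0}$. By (a) and (c), $e^{\lambda n-\psi}\le\|A\|\le e^{\lambda n+\psi}$. Lemma \ref{lem:tube}(ii) shows that $D\Psi_{-n,0}$ equals $A$ throughout the cell, up to a relative error $\lesssim\eps^\eta$. Hence $|v|\ge\|A\|/2$, and every fiber has velocity $w$ with $|w-v|\lesssim\eps^\eta|v|$. By \eqref{eq:adm}, fibers have length $\lesssim\eps^\eta$, so they do not wrap around the torus. Moreover,
\[
|A\be\wedge\be_+|=|\be\wedge A_{0,-n}\be_+|\le e^{-\lambda n+\psi}\lesssim\eps^\eta\,.
\]
So the angle between $v$ and $E_+$ is $\lesssim\eps^\eta$. The linear part of the chart of $Q(X_0)$ has condition number $O(\ell)$. Consequently, with probability $1-o(1)$, the bound $\|w-(V,0)\|_\infty\le\theta|V|$ holds in this chart along the entire fiber through $X_0$.

It remains to check the position of this fiber. With probability $1-o(1)$, the point $X_{-n}$ is at distance at least $h\eps^{\eta/2}$ from both ends of its segment. The fiber then extends on each side of $X_0$ by a length $\gtrsim he^{\lambda n}\eps^{\eta/2}\gtrsim\eps^{3\eta/2}$, which is much larger than $\delta$. Also with probability $1-o(1)$, the second coordinate of $X_0$ in the chart lies in $(4\theta,1-4\theta)$. The fiber is a graph over the first coordinate with slope at most $2\theta$. It therefore crosses $Q(X_0)$ horizontally. \qed

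\subsection{Smoothing below the diffusive scale}
The next lemma allows us to replace a point by a cell of side $o(\eps)$.

\begin{lemma}\label{lem:smooth}
Let $t\ge j+1$ be integers. Construct $X_t'$ by choosing a uniform point of $[X_j]_h$ and running the diffusion from time $j$ to time $t$ with fresh noise. Given $u$, the laws of $((X_s)_{s\le j},X_t)$ and $((X_s)_{s\le j},X'_t)$ are within total variation distance $2(1+M_j)h/\eps$. The same holds with time reversed, with $M_{j-1}$ in place of $M_j$.
\end{lemma}

\begin{proof}
By the Markov property, it suffices to compare the laws of $\Psi_{j,j+1}x$ and $\Psi_{j,j+1}x'$ for $|x-x'|\le2h$. The path $Y_s=\Psi_{j,s}x+(j+1-s)(x'-x)$ starts at $x'$ and ends at $\Psi_{j,j+1}x$. It solves the stochastic equation with an additional drift of size at most $2(1+M_j)h$. By Girsanov's theorem, its relative entropy with respect to the diffusion from $x'$ is at most $(1+M_j)^2h^2/\kappa$. Pinsker's inequality concludes the proof.
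\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}
Take $s=0$ and pass to Lagrangian coordinates. The function $v(t)=(S_{0,t}f)\circ\Phi_{0,t}$ is the energy solution of
\[
\partial_tv=\kappa\,\nabla\cdot(a\nabla v)\,,\qquad a=(D\Phi_{0,t})^{-1}(D\Phi_{0,t})^{-\top}\,,\qquad v(0)=f\,.
\]
Since $\Phi_{0,t}$ preserves volume, we have to estimate $\|v(t)-f\|_2$.

By Gronwall's inequality, $\|(D\Phi_{0,t})^{\pm1}\|\le e^{Mt}$, and the $\alpha$-H\"older seminorm of $D\Phi_{0,t}$ is at most $e^{3Mt}$. Put $R=2e^{6Mt_0}\ge t_0$. For $t\le t_0$ we obtain
\begin{equation}\label{eq:a}
R^{-1}\le a\le R\,,\qquad \|a(t,x)-a(t,y)\|\le R|x-y|^\alpha\,,\qquad \kappa\int_0^{t_0}\|\nabla v\|_2^2\dd t\le R\,,
\end{equation}
where the last bound is the energy inequality.

Let $h=\kappa^{1/4}$. Choose smooth functions $\chi_i$ with $\sum_i\chi_i^2=1$ and $|\nabla\chi_i|\le C/h$, whose supports have diameter at most $Ch$ and bounded overlap. Here and below $C$ depends only on $d$. Pick $x_i$ in the support of $\chi_i$, and put $a_i(t)=a(t,x_i)$. The $i$-th pile is the solution of
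\[
\partial_tw_i=\kappa\,\nabla\cdot(a_i\nabla w_i)\,,\qquad w_i(0)=\chi_if\,.
\]
Since $a_i$ does not depend on $x$, each Fourier coefficient of $w_i$ is multiplied by a number $m\in[0,1]$. The inequality $(1-m)^2\le1-m^2$ gives
\begin{equation}\label{eq:pile}
\|w_i(t)-w_i(0)\|_2^2\le\|w_i(0)\|_2^2-\|w_i(t)\|_2^2\,.
\end{equation}

We now show that the piles describe $v$ accurately. The errors $r_i=\chi_iv-w_i$ vanish at time $0$ and solve
\begin{gather*}
\partial_tr_i=\kappa\,\nabla\cdot(a_i\nabla r_i)+\kappa\,\nabla\cdot G_i+\kappa g_i\,,\\
G_i=\chi_i(a-a_i)\nabla v-v\,a_i\nabla\chi_i\,,\qquad g_i=-\nabla\chi_i\cdot a\nabla v\,.
\end{gather*}
By \eqref{eq:a} and the bounded overlap,
\[
\sum_i\|G_i\|_2^2\le CR^2\big(h^{2\alpha}\|\nabla v\|_2^2+h^{-2}\big)\,,\qquad
\sum_i\|g_i\|_2^2\le CR^2h^{-2}\|\nabla v\|_2^2\,.
\]
Let $\mathcal E(t)^2=\sum_i\|r_i(t)\|_2^2$. Both $\sum_i\|\chi_iv\|_2^2$ and $\sum_i\|w_i\|_2^2$ are at most $1$, so $\mathcal E\le2$. Testing the equation against $r_i$ and using $a_i\ge R^{-1}$ yields
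\[
\frac12\frac{\rm d}{{\rm d}t}\mathcal E^2\le\frac{\kappa R}4\sum_i\|G_i\|_2^2+2\kappa\Big(\sum_i\|g_i\|_2^2\Big)^{1/2}.
\]
Integrate in time, using \eqref{eq:a} and the Cauchy--Schwarz inequality. Since $R^4=16\kappa^{-3\alpha/25}$, we find for $t\le t_0$ that
\[
\mathcal E(t)^2\le CR^4\Big(h^{2\alpha}+\frac\kappa{h^2}+\frac{\sqrt\kappa}h\Big)\le CR^4\kappa^{\alpha/4}\le C\kappa^{\alpha/8}\,.
\]

Finally, the triangle inequality gives $\sum_i\|w_i(t)\|_2^2\ge\|v(t)\|_2^2-2\mathcal E(t)$. Combining this with \eqref{eq:pile},
\begin{align*}
\|v(t)-f\|_2&\le\mathcal E(t)+\Big(\sum_i\|w_i(t)-w_i(0)\|_2^2\Big)^{1/2}\\
&\le\mathcal E(t)+\big(\|f\|_2^2-\|v(t)\|_2^2+2\mathcal E(t)\big)^{1/2}\,.
\end{align*}
This proves the proposition. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The lower bound in Theorem \ref{th:cutoff}}
Fix $c<1$, and put $n=\lceil c\ell/\lambda\rceil$ and $\eta=(1-c)/2$. Apply Lemma \ref{lem:tube}(i) to the orbit through $X_0$ and, by stationarity, to the orbit through $X_{2n}$. With probability $1-o(1)$, the point $X_n$ is within $\eps^{\eta/2}$ of both $\Phi_{0,n}X_0$ and $\Phi_{2n,n}X_{2n}$. The pair $(X_0,X_{2n})$ then belongs to
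\[
\big\{(x,y):\ |\Phi_{0,n}x-\Phi_{2n,n}y|\le2\eps^{\eta/2}\big\}\,.
\]
For every $u$, this set has Lebesgue measure at most $4\pi\eps^\eta$. Hence $\beta(X_0,X_{2n})\to1$. Since $2n\ge c\,\tent$, this proves the first half of (i).

For (ii), note that
\begin{equation}\label{eq:FK}
(S_{0,t}\rho_0)(X_t)=\E[\rho_0(X_0)\mid u,X_t]\,.
\end{equation}
If $\rho_0$ is continuous, Jensen's inequality and Lemma \ref{lem:tube}(i), applied backward from $X_n$, give
\[
\E\|S_{0,n}\rho_0-U_{0,n}\rho_0\|_q^q\le\E\big|\rho_0(X_0)-\rho_0(\Phi_{n,0}X_n)\big|^q\to0\,.
\]
The operator $U_{0,n}$ is an isometry of $L^q$ and $S_{s,t}$ is a contraction. The first half of (ii) follows by density and monotonicity in time.

\subsection{The upper bound in Theorem \ref{th:cutoff}}
Put $K=\max\{3,20\lambda/\gamma\}$, and fix $\eta>0$ with $(K+4)\eta<1$. Define
\[
a=\lfloor(1-\eta)\ell/\lambda\rfloor\,,\qquad s=\lceil K\eta\ell/\lambda\rceil\,.
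\]
Let $h_0$ and $h_1$ be the largest dyadic numbers not exceeding $\eps/\ell$ and $\eps^\eta e^{-\lambda s}$, respectively. For small $\kappa$, the pairs $(h_0,a)$ and $(h_1,s)$ are admissible, and $h_1\le h_*$. Since $h_0=o(\eps)$ and $\E[M_0]<\infty$, the error in Lemma \ref{lem:smooth} with $h=h_0$ is $o(1)$ in expectation.

Let $(h,n)$ be admissible, let $Y$ be a function of $[X_{-n}]_h$, and let $t\ge a+1$ be an integer. By Proposition \ref{prop:screen}, $Q(X_0)$ screens $Y$ from $[X_a]_{h_0}$. By Lemma \ref{lem:smooth}, at a cost $o(1)$ we may replace $X_t$ by a function of $u$, $[X_a]_{h_0}$ and fresh randomness. So $Q(X_0)$ also screens $Y$ from $X_t$. Now \eqref{eq:screen} and the last assertion of Proposition \ref{prop:screen} give
\begin{equation}\label{eq:key}
\beta(Y,X_t)\le\min\big\{\beta(Y,[X_0]_{h_*}),\ \beta([X_0]_{h_*},X_t)\big\}+o(1)\,.
\end{equation}

\emph{Step 1: two coarse cells.} We claim that
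\begin{equation}\label{eq:step1}
\beta([X_0]_{h_*},[X_s]_{h_*})\to0\,.
\end{equation}
By Lemma \ref{lem:tube}(i), with probability $1-o(1)$ we have $|X_s-\Phi_{0,s}X_0|\lesssim\eps^{1-K\eta}\le\eps^{4\eta}$. This distance is $o(h_*)$, and $X_s$ is uniform. We may therefore replace $[X_s]_{h_*}$ by $[\Phi_{0,s}X_0]_{h_*}$.

For a cell $J$ of side $h_*$, let $f_J=\min\{1,h_*^{-2}{\rm dist}(\cdot,J^c)\}$. Then $f_J\le\mathbf 1_J$, $\int f_J\ge(1-4h_*)h_*^2$ and $\|\nabla f_J\|_2\le h_*^{-1}$. By \eqref{eq:mix}, any two cells satisfy
\[
\P(X_0\in J,\ \Phi_{0,s}X_0\in J'\mid u)\ge(1-8h_*)h_*^4-De^{-\gamma s}h_*^{-2}\,.
\]
Sum the deficits over the $h_*^{-4}$ pairs of cells. Since $\gamma s\ge20\eta\ell$, the total variation distance from the product law is at most
\[
8h_*+De^{-\gamma s}h_*^{-6}\le8h_*+64D\eps^{2\eta}\,.
\]
Dominated convergence proves \eqref{eq:step1}.

\emph{Step 2: a coarse cell and a point.} Apply \eqref{eq:key} with $(h,n)=(h_1,s)$, $Y=[X_{-s}]_{h_*}$ and $t=a+1$. The first term of the minimum tends to zero, by \eqref{eq:step1} and stationarity. Shifting time by $s$, we obtain
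\begin{equation}\label{eq:step2}
\beta([X_0]_{h_*},X_{s+a+1})\to0\,.
\end{equation}
Suppose that $\rho_0$ has mean zero and is constant on the cells of a fixed dyadic mesh. For small $\kappa$, \eqref{eq:FK} gives
\[
\E\|S_{0,s+a+1}\rho_0\|_1\le2\|\rho_0\|_\infty\,\beta([X_0]_{h_*},X_{s+a+1})\to0\,.
\]
By the maximum principle, the convergence also holds in $L^q$. By density and contractivity, it extends to all mean-zero $\rho_0\in L^q$. We have $s+a+1\le(1+K\eta)\ell/\lambda+2$, and $\eta$ is arbitrarily small. This completes the proof of (ii).

\emph{Step 3: two points.} Apply \eqref{eq:key} with $(h,n)=(h_0,a)$, $Y=[X_{-a}]_{h_0}$ and $t=s+a+1$. This time the second term of the minimum tends to zero, by \eqref{eq:step2}. Thus $\beta([X_{-a}]_{h_0},X_{s+a+1})\to0$. By the time-reversed form of Lemma \ref{lem:smooth}, at a cost $o(1)$ we may replace $X_{-a-1}$ by a function of $u$, $[X_{-a}]_{h_0}$ and fresh randomness. Hence
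\[
\mathsf d(2a+s+2)=2\beta(X_{-a-1},X_{s+a+1})\to0\,.
\]
Since $2a+s+2\le(1+K\eta/2)\,\tent+3$, this completes the proof of (i). \qed

\subsection{Proof of Theorem \ref{th:dis}}
Put
\[
T=\Big\lceil\frac2\gamma\log\frac1\kappa\Big\rceil\,,\qquad N=\Big\lceil\frac{400M}{\alpha\gamma}\Big\rceil+1\,.
\]
For small $\kappa$ we have $2\le T\le Nt_0$ and $D\le\kappa^{-1/2}$. Let $\rho_0$ have mean zero and unit $L^2$ norm, and write $\rho_t=S_{0,t}\rho_0$. The energy lost by time $T$ is
\[
\mathcal L=1-\|\rho_T\|_2^2=2\kappa\int_0^T\|\nabla\rho_t\|_2^2\dd t\le1\,.
\]
We claim that $\mathcal L\ge1/(4N)$.

Choose $s\in[0,1]$ and $t\in[T-1,T]$ such that $\|\nabla\rho_s\|_2^2$ and $\|\nabla\rho_t\|_2^2$ are at most $1/\kappa$. Transport over a time at most $1$ increases the $L^2$ norm of the gradient by a factor at most $e^M$. So \eqref{eq:mix} gives
\[
|\langle\rho_t,U_{s,t}\rho_s\rangle|=|\langle U_{t,T}\rho_t,\,U_{0,T}U_{s,0}\rho_s\rangle|\le De^{-\gamma T}e^{2M}\kappa^{-1}\le e^{2M}\kappa^{1/2}\,.
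\]
Next, cut $[s,t]$ into $N$ intervals of length at most $t_0$, and apply Proposition \ref{prop:compare} on each. The operators $U$ are isometries, and the energy losses add up to at most $\mathcal L$. By the triangle and Cauchy--Schwarz inequalities,
\[
\|\rho_t-U_{s,t}\rho_s\|_2\le\sqrt{N\mathcal L}+C_dN\kappa^{\alpha/32}\,.
\]
The last two displays imply
\[
1-\mathcal L\le\|\rho_t\|_2^2\le\sqrt{N\mathcal L}+C_dN\kappa^{\alpha/32}+e^{2M}\kappa^{1/2}\,.
\]
If $\mathcal L<1/(4N)$, then the left-hand side exceeds $3/4$, while the right-hand side is at most $1/2+o(1)$. This proves the claim for $\kappa\le\kappa_0$.

The same argument applies from every integer starting time. After $6N$ consecutive intervals of length $T$, the squared norm is at most $(1-\frac1{4N})^{6N}\le\frac14$ times its initial value. An arbitrary starting time costs one more unit of time. Therefore $\tdis\le6NT+1$. \qed

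\end{document}
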